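\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\def\co{\colon\thinspace}
\def\d{\delta}
\def\e{\epsilon}
\def\g{\gamma}
\def\s{\sigma}
\def\R{\mathbf R}
\def\H{\mathbf H}
\def\Ad{\mathrm{Ad}}
\def\PSL{\mathrm{PSL}_2(\mathbf R)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Nothing}[thm]{$\!\!\!$}
\newenvironment{nothing}{\begin{Nothing}\rm}{\end{Nothing}}
\begin{document}
\title{Surface subgroups for variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the fundamental group of a closed $n$-manifold with sectional curvatures in $[-1-\e,-1]$ contains a quasiconvex closed surface group, where $\e>0$ depends only on $n$. The surfaces are assembled from hexagons of bounded size, and no mixing is used. The same construction gives surface subgroups for all closed locally symmetric spaces of noncompact type.
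\end{abstract}

\section{Introduction}

By a theorem of J.~Kahn and V.~Markovic~\cite{KM1}, every closed hyperbolic $3$-manifold contains a closed $\pi_1$-injective surface that is almost totally geodesic. Surface subgroups were later found in all closed negatively curved locally symmetric spaces by U.~Hamenst\"adt~\cite{Ham} and by Kahn and Z.~Rao~\cite{KR}. Whether they exist in variable negative curvature is a basic case of M.~Gromov's question on surface subgroups of one-ended hyperbolic groups. We answer it when the curvature is pinched by a constant that depends on the dimension alone.

\begin{thm}\label{main}
For any $n\ge 3$ and $R>1$ there is $\e=\e(n,R)>0$ with the following property. Let $M$ be a closed Riemannian $n$-manifold with sectional curvatures in $[-1-\e,-1]$. Then there are a closed hyperbolic surface $S$ and a $\pi_1$-injective map $S\to M$ that lifts to a quasi-isometric embedding $f\co\H^2\to\tilde M$ with multiplicative constant $1+1/R$.

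Furthermore, given a tangent $2$-plane $\Pi$ of $\tilde M$, one can arrange that the image of $f$ passes within $1/R$ of $\exp(\xi)$ for every $\xi\in\Pi$ with $|\xi|\le R$.
\end{thm}

The point is that $\e$ does not depend on $M$. I.~Belegradek~\cite{Bel} deduced from his compactness theorem that $M$ is diffeomorphic to a hyperbolic manifold once $\e$ is small in terms of $\pi_1(M)$. For such $\e$ a surface subgroup comes from the results quoted above. No such reduction is possible for $\e=\e(n)$. Indeed, for all $n\ge4$ and $\e>0$, Gromov and W.~Thurston~\cite{GT} and P.~Ontaneda~\cite{Ont} constructed closed manifolds with this pinching that are not homotopy equivalent to locally symmetric spaces. Those examples are built from arithmetic pieces, whereas Theorem~\ref{main} assumes nothing about the structure of $M$.

The proof in~\cite{KM1} glues pairs of pants with very long cuffs, which are supplied by exponential mixing of the frame flow. The admissible error in the gluing tends to zero as the cuffs get longer, so a fixed error caused by variable curvature is eventually too large.

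We use instead hexagons of one fixed size, for which a fixed error is harmless. We first choose a finite, equidistributed family of closed framed curves that are almost geodesic. We then consider all almost regular right-angled hexagons with three alternate sides on these curves. A closed surface results from any nonnegative combination of hexagons whose boundary is the sum of the curves. Such a combination is first found up to a small error, by transplanting an exact solution from $\H^n$. The error is a $1$-cycle that changes sign under a reflection of frames. This reflection is chain homotopic to the identity by a homotopy that is local in $\tilde M$, so the error can be removed at a cost independent of $M$.

The construction needs little from the model space, and it also yields the following.

\begin{thm}\label{lattices}
The fundamental group of any closed locally symmetric space of noncompact type contains a quasi-isometrically embedded fundamental group of a closed hyperbolic surface.
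\end{thm}

In higher rank the closest earlier result is due to Kahn, F.~Labourie and S.~Mozes~\cite{KLM}. They work under a ``flip assumption'', which covers complex semisimple groups but not arbitrary lattices in split groups such as $\mathrm{SL}_3(\R)$. To our knowledge the general case is new.

Several ideas below have precedents. Correcting an almost balanced collection of pieces by a homology computation is the strategy of Kahn and Markovic in their proof of the Ehrenpreis conjecture~\cite{KM2}; see also~\cite{LM}. Passing from an invariant measure to a finite set by solving linear equations over $\mathbf Q$ was used by L.~Bowen~\cite{Bow} to perturb free groups into lattices. Surfaces with trivalent spines that bound prescribed equidistributed words in a free group were constructed by D.~Calegari and A.~Walker~\cite{CW}.

We do not settle the case of arbitrary negative curvature, and our $\e$ is not explicit.

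The paper is organized as follows. Section~2 fixes notation, and Section~3 reduces the problem to a linear equation. Section~4 contains two computations in the homogeneous model. The equation is solved approximately in Section~5 and exactly in Section~6, where Theorem~\ref{main} is proved. Theorem~\ref{lattices} is proved in Section~7.

\section{Preliminaries}

\begin{nothing}\label{frames}
{\bf Frames.}
For a complete Riemannian manifold $N$, let $F(N)$ be the bundle of orthonormal pairs $(e_1,e_2)$, with its natural metric and volume $\mu$. Let $\ell$ be the side length of the regular right-angled hexagon in $\H^2$. We use four diffeomorphisms of $F(N)$, written on the right:

$\bullet$ $c$ is parallel translation for time $\ell$ along the geodesic tangent to $e_1$;

$\bullet$ $\iota$ takes $(e_1,e_2)$ to $(-e_1,-e_2)$, and $\tau$ takes it to $(-e_1,e_2)$;

$\bullet$ $s$ is parallel translation for time $\ell$ along the geodesic tangent to $e_2$, followed by $\iota$.

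They preserve $\mu$ and commute with the isometries of $N$. The maps $\iota,\tau$ are commuting isometries, and
\[
s^2=\iota^2=\tau^2=1,\qquad s\tau=\tau s,\qquad \iota c\iota=\tau c\tau=c^{-1}.
\]
If $N=\H^n$, then also $(cs)^3=1$, as one sees by walking around the hexagon.
\end{nothing}

\begin{nothing}\label{models}
{\bf Homogeneous models.}
Identify $\PSL$ with the space of positively oriented frames of $\H^2$. Then $c,s,\iota$ become elements of $\PSL$, and $c=a_\ell$ where $a_t$ is the geodesic flow. Let $G$ be a connected semisimple Lie group with trivial center, containing a copy of $\PSL$ with compact centralizer $L$. Give $X=G/L$ a $G$-invariant metric and let $o$ be its base point. The group $\PSL$ acts on $X$ on the right. This action commutes with $G$, so it is by bilipschitz maps, and it preserves volume.

The main example is $G=\mathrm{SO}_0(n,1)$, $L=\mathrm{SO}(n-2)$ with $n\ge3$. Then $X=F(\H^n)$ and $H_1(X;\R)=0$.
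\end{nothing}

\begin{nothing}\label{complex}
{\bf Hexagon complexes.}
Let $Y$ be $F(N)$, or $X$, or a quotient of $X$ by a torsion-free lattice. A {\it set over $Y$} is a set $V$ with a permutation, again denoted $c$, and a map $v\mapsto\bar v\in Y$. We call $\bar v$ the {\it position} of $v$, and we call the orbits of $c$ {\it lines}. For instance, $Y$ is a set over itself.

Let $\d>0$ be small. A pair $(u,v)$ in $V$ is a {\it $\d$-seam} if $d(\bar us,\bar v)<\d$ and $d(\bar vs,\bar u)<\d$. A cyclically ordered triple $(v_1,v_2,v_3)$ is a {\it $\d$-hexagon} if each $(v_ic,v_{i+1})$ is a $\d$-seam.

The $2$-complex $K_\d(V)$ has vertex set $V$. It has a {\it line edge} $[v]$ from $v$ to $vc$ for each $v$, an edge $[u,v]=-[v,u]$ for each $\d$-seam, and a $2$-cell for each $\d$-hexagon, with
\[
\partial(v_1,v_2,v_3)=\sum_{i\in\mathbf Z/3}\bigl([v_i]+[v_ic,v_{i+1}]\bigr).
\]
Chains have real coefficients. We write $\Lambda$ for the $1$-cycle $\sum_v[v]$.
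\end{nothing}

\begin{nothing}\label{charts}
{\bf Charts.}
To prove Theorem~\ref{main} it is enough to take any sequence of closed $n$-manifolds $M_k$ with curvatures in $[-1-\e_k,-1]$, where $\e_k\to0$, and to establish the conclusion for all large $k$. We may assume that $M_k$ is oriented.

We may also assume that each covariant derivative of the curvature is bounded independently of $k$. To see this, run the Ricci flow for a short time depending only on $n$. The curvature stays bounded and its derivatives become bounded~\cite{BMR,Shi}. Let $E$ be the difference between the curvature tensor and the tensor of constant curvature $-1/(1+2(n-1)t)$. It satisfies $(\partial_t-\triangle)|E|^2\le C|E|^2$, so $|E|=O(\e_k)$ by the maximum principle. After rescaling, the new metric has curvature $-1+O(\e_k)$ and is $(1+O(\e_k))$-bilipschitz to the old one.

A positively oriented orthonormal $n$-frame $p$ of $\tilde M_k$ gives a diffeomorphism $\H^n\to\tilde M_k$ by matching normal coordinates. As $k\to\infty$, the pullback metrics converge to the hyperbolic metric smoothly on compact sets, uniformly in $p$. The differential of this diffeomorphism, followed by the Gram-Schmidt process, is a {\it chart}
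\[
\chi_p\co X=F(\H^n)\to F(\tilde M_k).
\]
We have $\chi_{\g p}=\g\chi_p$ for each deck transformation $\g$. In any chart $\chi_{p_0}$, the metric, the volume and the maps $c,s$ converge smoothly on compact sets to those of $X$. The Gram-Schmidt process also identifies the frames $p$ with the elements $g\in G$, and then $\chi_{p_0}^{-1}\chi_p(x)$ converges to $gx$ smoothly on compact subsets of $G\times X$. All of this is uniform in $p_0$.

By Rauch comparison, normal coordinates of the old metric are almost isometric to those of $\H^n$ on balls of fixed radius. So the disc $\{\exp(\xi)\}$ of Theorem~\ref{main}, taken in the old metric and viewed in a chart at its center, is within $o(1)$ of a totally geodesic disc. Thus the change of metric is harmless.
\end{nothing}

\begin{nothing}\label{samples}
{\bf Samples.}
Let $M=M_k$, $\Gamma=\pi_1(M)$ and $Y=F(\tilde M)$. An {\it $\eta$-sample} is a set $V$ over $Y$ together with commuting involutions $\iota,\tau$, a number $m>0$, a Borel partition of almost all of $Y$ into sets $Q$ of positive measure, and a partition of $V$ into finite sets $V_Q$. We require that $\Gamma$ acts on $V$ freely with finitely many orbits, preserving all this structure, and that the following hold:

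(1) positions commute with $\iota$ and $\tau$, and $d(\overline{vc},\bar vc)<\eta$;

(2) $\iota c\iota=\tau c\tau=c^{-1}$, and neither $\iota$ nor $c\iota$ fixes a point of $\Gamma\backslash V$;

(3) $Q$ lies within $\eta$ of $\bar v$ for each $v\in V_Q$, and $|m\,\#V_Q/\mu(Q)-1|<\eta$.

To {\it round} a point of $Q$ is to replace it by a uniformly random element of $V_Q$.

Chains in $K_\d(V)$ are always taken to be $\Gamma$-invariant. The norm $\|\cdot\|$ of a chain is the largest absolute value of a coefficient, after dividing coefficients of line edges by $m$, of seams by $m^2$, and of hexagons by $m^3$. The involution $\tau$ acts isometrically on chains and commutes with $\partial$:
\[
\tau[u,v]=[u\tau,v\tau],\quad \tau[v]=-[vc\tau],\quad
\tau(v_1,v_2,v_3)=-(v_3c\tau,v_2c\tau,v_1c\tau).
\]
In particular, $\tau\Lambda=-\Lambda$, and $-\tau$ preserves nonnegative $2$-chains.
\end{nothing}

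\begin{lem}\label{samples exist}
There is an $\eta$-sample for every $\eta>0$.
\end{lem}
\begin{proof}
Put $\nu=\tau\iota$, which commutes with $c$. The groups $D=\{1,\nu,\tau,\iota\}$ and $D'=\{1,\nu,c\tau,c\iota\}$ act freely on $F(M)$, because a geodesic segment cannot equal its own reverse. Choose finite partitions $\{P\}$ and $\{P'\}$ of $F(M)$ into very small Borel sets that are freely permuted by $D$ and $D'$, respectively.

The matrix $\mu(P\cap P')$ is $\nu$-invariant, its row sums are $D$-invariant, and its column sums are $D'$-invariant. These are rational linear conditions. So the matrix can be approximated by a rational one that satisfies them and has the same zero entries. Write it as $mN_{P,P'}$ with integers $N_{P,P'}$, and take disjoint sets $V_{P\cap P'}$ of these cardinalities.

Let $\nu$ act on their union, covering its action on the indices. This extends to a free action of $D$ that permutes the rows as $D$ permutes the sets $P$. It also extends to a free action of $D'$ that permutes the columns. Define $c$ as the product of $c\tau\in D'$ and $\tau\in D$. Give the elements in the row $P$ positions in $P$, equivariantly under $D$. If the partitions are fine enough, all this lifts to $Y$ and satisfies (1)--(3).
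\end{proof}

\section{From chains to surfaces}

Tile $\H^2$ by regular right-angled hexagons. The geodesics of the tiling fall into two families, each consisting of disjoint geodesics. A {\it corner frame} is a positively oriented frame at a vertex of the tiling with $e_1$ tangent to the first family. Corner frames are permuted by $c,s,\iota$, and two of them at bounded distance differ by a word of bounded length in these elements.

\begin{prop}\label{surface}
Let $V$ be a sample, and let $w$ be a nonnegative $2$-chain in $K_\Delta(V)$ whose boundary is a positive multiple of $\Lambda$. Let $v_0\in V$. Then there are a closed surface $S$ covered by the tiled plane $\H^2$, a homomorphism $\phi\co\pi_1(S)\to\Gamma$, and a $\phi$-equivariant map $\Phi$ from the corner frames to $V$ such that $v_0$ is in the image and
\[
\Phi(xc)=\Phi(x)c,\qquad \Phi(x\iota)=\Phi(x)\iota,\qquad
(\Phi(x),\Phi(xs))\ \text{is a $\Delta$-seam}.
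\]
\end{prop}
\begin{proof}
Being torsion free, $\Gamma$ acts freely on $K_\Delta(V)$, and we work in the finite quotient complex. The conditions on $w$ are rational, so we can assume that $w$ is integral. For each $2$-cell take as many regular right-angled hexagons as $w$ prescribes. Every seam occurs equally often with both orientations, so the corresponding sides can be glued in pairs. The result is a compact oriented hyperbolic surface $S_0$ with geodesic boundary, possibly disconnected. Along $\partial S_0$ a side labeled $[v]$ is followed by a side labeled $[vc]$. Thus $\partial S_0$ covers the lines of $\Gamma\backslash V$, all with the same total degree.

Let $d_i$ be the degrees of the individual boundary circles, and let $d$ be a large common multiple. Cap the $i$-th circle with a disc that has a cone point of order $d/d_i$. Each component of the resulting orbifold has negative Euler characteristic, hence is finitely covered by a surface. Remove the discs from these surfaces, and take suitable numbers of copies. We get a cover $S_1\to S_0$ of constant degree in which every boundary circle covers its line with degree $d$. Hence all lines are covered by the same number of circles.

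By~\ref{samples}(2), $\iota$ takes each line of $\Gamma\backslash V$ to a different line and reverses its direction. Glue the boundary circles of $S_1$ in pairs by lifts of $\iota$. Four hexagons meet at each vertex of the resulting closed surface, so it is hyperbolic. Let $S$ be a component in which the orbit of $v_0$ occurs as a label.

Let $K'$ be $K_\Delta(V)$ with its lines identified by $\iota$. The labels define a map $S\to\Gamma\backslash K'$, which lifts to a map $\H^2\to K'$ equivariant under some homomorphism $\phi$. A corner frame at a vertex has $e_2$ pointing into one of the two adjacent lifts of $S_1$. Let $\Phi$ assign to it the label of the vertex on that side. For a suitable lift, $\Phi$ has all the stated properties.
\end{proof}

\begin{lem}\label{local to global}
Given $R$, there is $\Delta>0$ such that the following holds for all large $k$. If an $\eta$-sample for $M_k$ with $\eta<\Delta$ carries a chain $w$ as in~\ref{surface}, then $M_k$ satisfies the conclusion of Theorem~\ref{main}.
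\end{lem}
\begin{proof}
Send each vertex of the tiling to the foot point of $\overline{\Phi(x)}$, where $x$ is a corner frame at that vertex. Triangulate the hexagons and extend by geodesic coning to a $\phi$-equivariant map $f\co\H^2\to\tilde M_k$.

For any word $\theta$ of bounded length in $c,s,\iota$, the position of $\Phi(x\theta)$ is within $O(\Delta)$ of $\overline{\Phi(x)}\theta$. View $f$ in a chart that takes $o$ to $\overline{\Phi(x)}$. By~\ref{charts}, on a ball of any given radius about $x$ it is as close as we wish to the standard inclusion $\H^2\to\H^n$, provided $\Delta$ is small and $k$ is large. Since $\bar v_0$ can be chosen within $\eta$ of any frame, this gives the last assertion of Theorem~\ref{main}.

Now fix a large $T$, and arrange that $f$ changes distances of size at most $4T$ by at most $1$. Divide a geodesic segment of length at least $T$ in $\H^2$ by points $y_i$ into pieces of equal length $t\in[T,2T]$. Then
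\[
|d(fy_i,fy_{i+1})-t|\le1,\qquad d(fy_{i-1},fy_{i+1})\ge 2t-1.
\]
In a $\d_0$-hyperbolic space, a sequence with $d(x_{i-1},x_{i+1})\ge\max d(x_i,x_{i\pm1})+2\d_0+a$ for some $a>0$ satisfies $d(x_i,x_j)\ge a|i-j|$; see~\cite[Chapter 5]{GH}. Hence
\[
(t-C)|i-j|\le d(fy_i,fy_j)\le(t+1)|i-j|
\]
for a universal $C$. So for $T$ large in terms of $R$, the map $f$ is a quasi-isometric embedding with the required constant. In particular, the kernel of $\phi$ is finite, and therefore trivial.
\end{proof}

\section{The homogeneous model}

In this section $X=G/L$ is any model as in~\ref{models}. We first decide which cycles are boundaries of combinations of hexagons.

Let $Y$ be $X$ or a quotient of $X$ by a torsion-free cocompact lattice, and assume that the orbits of $\mathrm{SO}(2)\subset\PSL$ are zero in $H_1(Y;\R)$. Join $1$ to $c$ by the path $a_t$, and fix a path from $1$ to $s$ in $\PSL$. Let $V$ be a set over $Y$ in which $\overline{vc}$ is always close to $\bar vc$. An oriented edge $e$ of $K_\d(V)$ determines a path $\g_e$ in $Y$ between the positions of its ends: follow the orbit of the appropriate fixed path, and then a short geodesic.

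The boundary of a hexagon gives a loop homotopic to the orbit of a loop in $\PSL$, and so does a seam followed by its reverse. Such loops are null-homologous. So for small $\d$ each finite $1$-cycle has a {\it class} in $H_1(Y;\R)$, which vanishes on boundaries.

Let $U=Y\times\mathbf N\times\mathbf Z$, where $(y,j,i)$ has position $yc^i$ and $c$ adds $1$ to $i$. Thus infinitely many lines of $U$ pass over each point. Let $K^0_\d\subset K_\d(U)$ be the subcomplex in which only seams between different lines are allowed.

\begin{lem}\label{homology}
There is $A\ge1$ such that, for all small $\d$, every finite $1$-cycle in $K^0_\d$ of class zero bounds a finite $2$-chain in $K^0_{A\d}$.
\end{lem}
\begin{proof}
In this proof ``near'' means that positions are within a bounded multiple of $\d$. The multiples depend only on the Lipschitz constants of $c^{\pm1}$ and $s$, and $A$ is chosen to exceed all of them. Auxiliary vertices are always taken on new lines. We write $\sim$ for equality modulo boundaries in $K^0_{A\d}$.

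Let $x'$ be near $x$, and let $y,y'$ be near $\bar xs$. Pick $t$ with position $\bar xscs$. The alternating sum of the four hexagons obtained from $(xc^{-1},y,t)$ by replacing $x$ with $x'$, or $y$ with $y'$, shows that
\[
[x,y]+[y,x']\sim[x,y']+[y',x'].
\]
Denote this chain modulo $\sim$ by $\langle x,x'\rangle$. For three vertices near one another we can use a common $y$, so $\langle x,x'\rangle+\langle x',x''\rangle=\langle x,x''\rangle$.

Given $x,x'\in U$ and a path $\g$ from $\bar x$ to $\bar x'$, subdivide $\g$ finely, lift the division points to $U$, and add up these chains. The sum $\langle x,\g,x'\rangle$ depends only on $x,x'$ and the homotopy class of $\g$. On loops it is a homomorphism to a real vector space, so it factors through $H_1(Y;\R)$.

For an edge $e$ from $x$ to $x'$, put $\beta(e)=e-\langle x,\g_e,x'\rangle$. It suffices to show that $\beta$ vanishes. By definition $[x,y]+\langle y,y'\rangle\sim[x,y']$, and similarly at the other end of a seam. Hence $\beta$ takes the same value on nearby seams. Next, the difference of two hexagons $(x,y,t)$ and $(x',y,t)$ gives
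\[
[x]+\langle xc,x'c\rangle\sim\langle x,x'\rangle+[x'],
\]
so $\beta$ takes the same value on nearby line edges. As $Y$ is connected, $\beta$ has one value $\beta_1$ on all oriented seams and one value $\beta_2$ on all line edges. Reversing a seam gives $2\beta_1=0$, and any hexagon gives $3\beta_1+3\beta_2=0$.
\end{proof}

Note that the chains $\langle x,\g,x'\rangle$ are paths of seams. Thus any two points of $Y$ are joined by a sequence of $\d$-seams, and the classes of closed sequences span $H_1(Y;\R)$.

\begin{nothing}\label{patches}
{\bf Patches.}
A {\it patch} is obtained from a {\it central} hexagon in $X$ by repeatedly attaching a hexagon along a seam of the boundary, so that this seam cancels. The boundary of a patch consists of line edges and of the remaining seams, which we call {\it outer}. Each attached hexagon extends the two lines at the ends of the seam and brings in one new line. Thus a patch of a given combinatorial type is determined by base points $x_i\in X$, one for each line, and its vertices have the form $x_ic^j$.

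Consider a smooth family of patches parametrized by a manifold $\Omega$ with a smooth compactly supported probability measure. Translate the patches by $g\in G$, weighted by Haar measure. Every vertex is then distributed according to the volume of $X$, for a suitable normalization of Haar measure. In the same way each outer seam defines a $G$-invariant measure on $X^2$, and the central hexagon defines one on $X^3$.
\end{nothing}

The next proposition says that the outer seams can be made to cancel on average, while being much more accurate than the central hexagon.

\begin{prop}\label{balanced patches}
Given $B,\Delta>0$, for all small $\d$ there is such a family with the following properties.

(1) Its hexagons are $\Delta$-hexagons, and its outer seams are $\d$-seams.

(2) The maps $G\times\Omega\to X^2$ and $G\times\Omega\to X^3$ given by the outer seams and by the central hexagon are submersions. Hence the above measures have smooth densities.

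(3) The sum of the densities of the outer seams is symmetric on $X^2$.

(4) The density of the central hexagon is positive at every $B\d$-hexagon.
\end{prop}
\begin{proof}
We build patches in $G$ and project them to $X$. A pair $(g,g\s)$ with $\s$ near $s$ is a seam with {\it label} $\s$. Put
\[
\s'*\s''=c\s'c\s''c,
\]
and note that $s*s=s$. If $\s=\s'*\s''$, then attaching the hexagon $(g,\,gc\s',\,gc\s'c\s'')$ replaces the seam $(g,g\s)$ by two seams with labels $\s'$ and $\s''$. So any expression of a label as an iterated $*$-product describes a way of attaching hexagons. We identify tangent spaces of $G$ with its Lie algebra $\mathfrak g$ by right translation.

First, we make the outer seams come in pairs. For $\s_1,\s_2\in G$ and $l\in L$ let
\[
\Psi_0(\s_1,\s_2,l)=(\s_1*\s_1^{-1})*\bigl(\s_2*(\s_2^{-1}l)\bigr).
\]
We claim that $\Psi_0$ is a submersion at $(s,s,1)$. The variable $\s_i$ occurs only in the subword $\s_ic\s_i^{-1}$. So the image of the partial differential in $\s_i$ is the image of $1-\Ad(\g_i)$, where $\g_1$ and $\g_2$ are the conjugates of $c$ by $c^2s$ and $csc^2s$. The axes of $\g_1,\g_2$ are two different geodesics of the first family of the tiling. Hence $\g_1,\g_2$ generate a Zariski dense subgroup of $\PSL$, and their common fixed space in $\mathfrak g$ is the Lie algebra $\mathfrak l$ of $L$. The two images therefore span the orthogonal complement of $\mathfrak l$ for the Killing form. This form is definite on $\mathfrak l$, and varying $l$ gives $\mathfrak l$. The claim follows.

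Second, we spread an error over many seams. Let
\[
\Psi_1(\s_0,\dots,\s_N)=(\cdots((\s_0*\s_1)*\s_2)\cdots)*\s_N .
\]
At $(s,\dots,s)$ the partial differentials in $\s_N,\dots,\s_1$ are $\Ad(c^jsc)$, $j=1,\dots,N$. Let $\mathfrak p$ be the sum of the eigenspaces of $\Ad(c)$ with eigenvalues $\ge1$. Any $\xi\in\mathfrak p$ can be written as
\[
\xi=\sum_{j=1}^N\Ad(c^jsc)\xi_j,\qquad \xi_j=\frac1N\Ad(c^jsc)^{-1}\xi ,
\]
and $|\xi_j|\le C|\xi|/N$ with $C$ independent of $N$. The $*$-product of two copies of $\Psi_1$ in independent variables has the same property for $\xi$ in $\mathfrak p+\Ad(cs)\mathfrak p$. This sum is all of $\mathfrak g$. Indeed, $\mathfrak p$ is invariant under the stabilizer in $\PSL$ of one endpoint of the axis of $c$, and $cs$ moves that endpoint. So by the Bruhat decomposition the sum is conjugate to $\mathfrak p+\Ad(\iota)\mathfrak p=\mathfrak g$.

Substitute a copy of $\Psi_0$ for each variable of $\Psi_1*\Psi_1$. We get a map $\Psi\co Z\to G$, where $Z=(G\times G\times L)^{2N+2}$ has the maximum metric. Let $z_0\in Z$ be the point with all entries $(s,s,1)$. The differential of $\Psi$ at $z_0$ has a right inverse of norm at most $C'/N$, with $C'$ independent of $N$. Hence for small $\rho$ the image of the $\rho$-ball about $z_0$ contains the ball of radius $N\rho/2C'$ about $s$.

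Let $\Omega$ be the set of triples $(z_1,z_2,z_3)$ in the $2\rho$-ball about $z_0$ that satisfy
\[
c\Psi(z_1)\,c\Psi(z_2)\,c\Psi(z_3)=1 .
\]
Each triple defines a patch whose central hexagon starts at $1\in G$ and has seams labeled $\Psi(z_i)$. Since $\Psi$ is a submersion near $z_0$, the set $\Omega$ is a manifold. For the same reason each projection $z_i$, and the map $(\Psi(z_1),\Psi(z_2))$, is a submersion on $\Omega$. This gives (2). Take a smooth compactly supported probability measure on $\Omega$ whose density is positive whenever all $z_i$ lie in the $\rho$-ball.

The outer seams come in pairs with labels $\s$ and $\s^{-1}l$, where $l\in L$. If $g$ is distributed by Haar measure, then $(gL,g\s^{-1}L)$ has the same distribution as $(g\s L,gL)$, because $G$ is unimodular. This gives (3).

Let $\rho=\d/C''$, where $C''$ is independent of $N$ and so large that the outer seams are $\d$-seams. Any $B\d$-hexagon in $X$ lifts to a hexagon in $G$ with labels within $O(B\d)$ of $s$. To see this, lift two seams in succession, and use $(cs)^3=1$ for the third. So (4) holds if $N$ is large in terms of $B$. With $N$ fixed, all labels tend to $s$ as $\d\to0$, which gives (1).
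\end{proof}

\section{An approximate solution}

We return to the manifolds $M_k$ and the model $X=F(\H^n)$. Let $\Delta$ be given by~\ref{local to global} and $A$ by~\ref{homology}. Apply~\ref{balanced patches} with $B=6A$ and with $\Delta/2$ in place of $\Delta$. Fix a sufficiently small $\d$ with $6A\d<\Delta$, and fix the corresponding family of patches. Let $\kappa$ be the number of line edges in the boundary of a patch. None of these choices depends on $k$.

\begin{prop}\label{approximate}
There is $b>0$ with the following property. Given $\theta>0$, let $k$ be large, and let $V$ be an $\eta$-sample for $M_k$, where $\eta$ is small in terms of $k$ and $\theta$. Then there is a nonnegative $2$-chain $w_0$ in $K_\Delta(V)$ such that

(1) the cycle $\partial w_0-\kappa m\Lambda$ lies in $K_{2\d}(V)$ and has norm less than $\theta$;

(2) every $4A\d$-hexagon has coefficient at least $bm^3$ in $w_0$.
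\end{prop}
\begin{proof}
Take a frame $p$ of $\tilde M_k$ and a point $\omega\in\Omega$, and let $x_i(\omega)$ be the base points of the lines of the patch. Round the points $\chi_p(x_i(\omega))$ independently to elements $v_i\in V$, and send each vertex $x_i(\omega)c^j$ to $v_ic^j$. For large $k$ and small $\eta$ this turns the patch into a sum of $\Delta$-hexagons of $V$. Its inner seams cancel exactly, and its outer seams are $2\d$-seams. Let $w_0$ be the expectation of this chain, integrated over $\omega$ and $p$. Here the volume on the frames $p$ is normalized in the same way as Haar measure in~\ref{patches}. The chain $w_0$ is nonnegative and $\Gamma$-invariant.

To compute its coefficients, first omit the rounding and consider the points $\chi_p(x_i(\omega))c^j$. A vertex, an outer seam and the central hexagon then give maps from the space of pairs $(p,\omega)$ to the first, second and third power of $F(\tilde M_k)$. By~\ref{charts}, in any chart these maps converge smoothly on compact sets to the corresponding submersions of the model. Only a bounded set of frames $p$ contributes over a given compact set. Hence for large $k$ the image measures have continuous densities, which converge to the model densities uniformly over all charts.

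Therefore, as $k\to\infty$, the density of each vertex tends uniformly to $1$. By~\ref{balanced patches}(3), the total density $h$ of the outer seams satisfies $\sup|h(x,y)-h(y,x)|\to0$. The closure of the set of $5A\d$-hexagons in $X$ is compact modulo $G$. So by~\ref{balanced patches}(4) there is $b>0$ such that, for large $k$ and small $\eta$, the density of the central hexagon is at least $2b$ at the positions of each $4A\d$-hexagon of $V$.

Now fix $k$ and let $\eta\to0$. The densities are uniformly continuous, and $c$ preserves $\mu$. By~\ref{samples}(1) and (3), the weight with which an outer seam is sent to a given pair $(u,v)$ is $m^2$ times its density at $(\bar u,\bar v)$, up to a uniform error $o(m^2)$. The same holds for line edges with $m$ in place of $m^2$, and for the central hexagon with $m^3$. Thus $\partial w_0$ has coefficient $m^2(h(\bar u,\bar v)-h(\bar v,\bar u)+o(1))$ on $[u,v]$, while its coefficient on $[v]$, divided by $m$, is close to $\kappa$. Both assertions follow.
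\end{proof}

\section{Removing the error}

\begin{prop}\label{homotopy}
There is a constant $C$, independent of $k$ and of the sample, such that the following holds for large $k$ and small $\eta$. For every $1$-cycle $z$ in $K_{2\d}(V)$ there is a $2$-chain $W$ in $K_{4A\d}(V)$ with
\[
\partial W=z-\tau z,\qquad \|W\|\le C\|z\|.
\]
\end{prop}
\begin{proof}
We construct a chain homotopy between $\tau$ and the identity in the model, and then copy it to $V$ using random vertices.

Fix a sequence $o=y_0,y_1,\dots,y_q=o\tau$ in $X$ whose consecutive terms form $\d$-seams. Let $\mathcal G\subset G$ be the compact set of all $g$ such that either $go=oc$, or $(o,go)$ is in the closure of the set of $2\d$-seams. For $g\in\mathcal G$ consider the loop in $K^0_{3\d}$ that passes successively over
\[
o,\quad go=gy_0,\ gy_1,\ \dots,\ gy_q=go\tau,\quad o\tau=y_q,\ y_{q-1},\ \dots,\ y_0=o .
\]
If $go=oc$, the steps from $o$ to $go$ and from $go\tau$ to $o\tau$ are line edges. Otherwise they are seams. Apart from the ends of these line edges, we place all vertices of the loop on different lines of $U$. Since $H_1(X;\R)=0$, the loop bounds a finite chain $T_g$ in $K^0_{3A\d}$ by~\ref{homology}.

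Choose a base point on each line involved in $T_g$, using a vertex of the loop if the line contains one. There is $r_g>0$ such that moving the base points by less than $r_g$, and their lines with them, leaves all hexagons of $T_g$ within tolerance $\frac72A\d$. By compactness there is a finite set $\mathcal G_0\subset\mathcal G$ such that every $g'\in\mathcal G$ satisfies $d(g'y_i,gy_i)<r_g/2$ for some $g\in\mathcal G_0$ and all $i$. Let $r$ be the minimum of $r_g/4$ over $g\in\mathcal G_0$. So far nothing depends on $k$.

By a {\it random point near} $y\in F(\tilde M_k)$ we mean a uniformly random element of $V$ with position within $r$ of $y$. By~\ref{charts} and~\ref{samples}(3), it takes any given value with probability $O(m)$, and a ball of bounded radius contains $O(1/m)$ elements of $V$. Here and below the implied constants are independent of $k$ and $V$.

For each $v\in V$ choose, $\Gamma$-equivariantly, a chart $\chi_v$ with $\chi_v(o)=\bar v$. Consider the path of seams from $v$ to $v\tau$ whose intermediate vertices are independent random points near $\chi_v(y_1),\dots,\chi_v(y_{q-1})$. Let $H(v)$ be the expectation of this $1$-chain.

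Orient the edges of $K_{2\d}(V)$ equivariantly, directing $[u]$ from $u$ to $uc$. Let $e$ be an edge from $u$ to $v$. For large $k$ and small $\eta$, the map $\chi_u^{-1}\chi_v$ is close on a large ball to some $g'\in\mathcal G$. Choose the corresponding $g\in\mathcal G_0$ equivariantly, and map the lines of $T_g$ to $V$ as follows.

$\bullet$ The vertices of the loop over $o,o\tau,go,go\tau$ go to $u,u\tau,v,v\tau$. We call their lines {\it anchored}.

$\bullet$ For $0<i<q$, the vertices over $y_i$ and $gy_i$ go to random points near $\chi_u(y_i)$ and $\chi_v(y_i)$, respectively.

$\bullet$ Any other base point, say over $y$, goes to a random point near $\chi_u(y)$.

The random points are independent, and the map is extended so as to commute with $c$. This is consistent when $e$ is a line edge, because $\tau c\tau=c^{-1}$ on $V$. By the choice of $r$, the image of $T_g$ lies in $K_{4A\d}(V)$. Its expectation $W_e$ satisfies
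\[
\partial W_e=e+H(v)-\tau e-H(u).
\]
If $z=\sum z_ee$ is a cycle, then the locally finite sum $W=\sum z_eW_e$ has boundary $z-\tau z$.

It remains to bound the coefficient in $W$ of a given hexagon $t$. The chains $T_g$, $g\in\mathcal G_0$, contain finitely many hexagons in all. So it is enough to bound the contribution of one of them, $t'$, with a given matching of its entries to those of $t$. The three entries of $t'$ lie on different lines, and any two of these lines are joined by a seam. The lines over $o$ and $o\tau$ run along the same geodesic of $\H^n$, so no seam joins them. The same is true for $go$ and $go\tau$. Hence at most one entry of $t'$ is anchored at each end of $e$. If $e$ is a line edge, at most one entry is anchored at all.

Let $j$ be the number of anchored entries. The other $3-j$ entries take their prescribed values with probability $O(m^{3-j})$, and only edges $e$ at bounded distance from $t$ contribute. If $e$ is a seam, then $t$ determines $j$ of its two ends. This leaves $O(m^{j-2})$ choices of $e$, each with $|z_e|\le m^2\|z\|$. If $e$ is a line edge, there are $O(m^{j-1})$ choices, each with $|z_e|\le m\|z\|$. In both cases the total is $O(m^3\|z\|)$.
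\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $b$ and $C$ be as in~\ref{approximate} and~\ref{homotopy}, and apply~\ref{approximate} with $\theta=b/C$. The chain $w_1=(w_0-\tau w_0)/2$ is nonnegative and again satisfies~\ref{approximate}(1) and (2). The cycle $z=\partial w_1-\kappa m\Lambda$ satisfies $\tau z=-z$. So~\ref{homotopy} gives a chain $W$ in $K_{4A\d}(V)$ with $\partial W=2z$ and $\|W\|\le b$. Then $w=w_1-W/2$ is a nonnegative chain in $K_\Delta(V)$, and $\partial w=\kappa m\Lambda$. By~\ref{local to global}, the conclusion of the theorem holds for $M_k$ when $k$ is large.
\end{proof}

\section{Locally symmetric spaces}

In this section we prove Theorem~\ref{lattices}. A reflection $\tau$ need not exist in the model. On the other hand, constants may now depend on the manifold, so the error can be removed by a global argument.

After passing to a finite cover, the fundamental group $\Gamma$ is a torsion-free cocompact lattice in a connected semisimple group $G$ with trivial center and no compact factors.

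Such a $G$ contains a copy of $\PSL$ with compact centralizer. Indeed, fix a maximal split torus. For each simple restricted root $\alpha$ take a nonzero root vector $e_\alpha$, and let $f_\alpha$ be its image under the Cartan involution. Then $[e_\alpha,f_\beta]=0$ for $\alpha\ne\beta$, and the brackets $[e_\alpha,f_\alpha]$ form a basis of the Lie algebra of the torus. So $\sum e_\alpha$ and a suitable combination of the $f_\alpha$ form an $\mathfrak{sl}_2$-triple with the element $h$ on which all simple roots equal $2$. The eigenvalues of $\mathrm{ad}(h)$ are even, so the triple integrates to $\PSL$. The centralizer of $h$ is the product of a compact group and the torus. An element of it that fixes $\sum e_\alpha$ fixes each $e_\alpha$, so its component in the torus is trivial.

Let $X=G/L$ be the resulting model and let $Y=\Gamma\backslash X$.

\begin{lem}\label{circles}
The orbits of $\mathrm{SO}(2)$ are zero in $H_1(Y;\R)$.
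\end{lem}
\begin{proof}
Let $\lambda$ be a closed $1$-form on $Y$, and let $\xi,\xi'$ be vector fields of the $\PSL$-action. These fields preserve volume, so $\lambda([\xi,\xi'])=\xi\lambda(\xi')-\xi'\lambda(\xi)$ has integral zero over $Y$. The generator of $\mathrm{SO}(2)$ is such a bracket. Hence the average of the periods of $\lambda$ over the orbits is zero. All these periods are equal, since $Y$ is connected.
\end{proof}

Thus~\ref{homology} applies to $Y$. The involutions $\iota$ and $c\iota$ act freely on $Y$, because they do not lie in $L$ and $\Gamma$ has no elliptic elements. So the proof of~\ref{samples exist}, with $\tau$ replaced by $\iota$, gives $\eta$-samples $V$ over $X$. Proposition~\ref{surface} does not involve $\tau$ and applies to them.

Fix $\Delta$ much smaller than the injectivity radius of $Y$. Then invariant chains in $K_\Delta(V)$ are the same as chains in $K_\Delta(\Gamma\backslash V)$, and every $1$-cycle has a class in $H_1(Y;\R)$. Choose $\d$ and a family of patches as in Section~5, with $A$ now the constant for $Y$.

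\begin{lem}\label{global}
There is $C$ such that, for small $\eta$, every $1$-cycle $z$ in $K_{2\d}(V)$ of class zero bounds a chain $W$ in $K_{4A\d}(V)$ with $\|W\|\le C\|z\|$.
\end{lem}
\begin{proof}
We follow the proof of~\ref{homotopy}, working in $Y$. Fix a point $y_*\in Y$. Cover $Y$ by finitely many closed balls, and for the $j$-th ball fix a sequence $h_j$ of $\d$-seams from its center to $y_*$. The balls can be taken so small that the first term of $h_j$ may be replaced by any point of the ball. Fix also closed sequences of $\d$-seams $b_i$ whose classes form a basis of $H_1(Y;\R)$.

Let $e$ be a line edge or a limit of $2\d$-seams in $Y$, running from the $j$-th ball to the $j'$-th. For suitable reals $\alpha_i$, the cycle $e+h_{j'}-h_j-\sum\alpha_ib_i$ has class zero. Lift it to $K^0_{3\d}$, with all vertices on different lines except the two ends of a line edge. By~\ref{homology} it bounds a finite chain in $K^0_{3A\d}$. As before, compactness gives a finite list of such chains and a radius $r$ that serve for all $e,j,j'$.

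For $v\in\Gamma\backslash V$ choose a ball containing $\bar v$. Let $H(v)$ be the expected path obtained from the corresponding $h_j$ by starting at $v$ and replacing all the other terms by independent random points near them. Let $B_i$ be the expected cycle obtained from $b_i$ by replacing all its terms in this way.

For an edge $e$ from $u$ to $v$, copy the appropriate chain from the list to $\Gamma\backslash V$. Anchor only the ends of $e$, and send all other base points to independent random points. The expectation $W_e$ has boundary $e+H(v)-H(u)$ plus a combination of the $B_i$. The count in the proof of~\ref{homotopy} gives $\|W\|\le C\|z\|$ for $W=\sum z_eW_e$. Finally, $\partial W-z$ is a combination of the $B_i$ and has class zero. Since the classes of the $B_i$ are linearly independent, $\partial W=z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lattices}]
The proof of~\ref{approximate} applies with the exact charts $x\mapsto gx$, $g\in G$. It gives a nonnegative chain $w_0$ with coefficients at least $bm^3$ on all $4A\d$-hexagons, such that the norm of $z=\partial w_0-\kappa m\Lambda$ tends to zero with $\eta$.

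The map $\iota$ of $Y$ permutes the closed curves determined by the lines, up to small homotopies, and reverses their directions. It is also isotopic to the identity. Hence $\Lambda$ has class zero, and so does $z$. For small $\eta$, Lemma~\ref{global} gives a nonnegative chain $w_0-W$ with boundary $\kappa m\Lambda$. Let $S,\phi,\Phi$ be the output of~\ref{surface}.

It remains to show that $\phi$ is a quasi-isometric embedding if $\Delta$ was chosen small. Write each positively oriented frame of $\H^2$, equivariantly, as $xh$, where $x$ is a corner frame and $h$ lies in a fixed bounded subset of $\PSL$. Put $\hat\Phi(xh)=\overline{\Phi(x)}h\in X$. Then $\hat\Phi(ya_t)$ is within $O(\Delta)$ of $\hat\Phi(y)a_t$ for all frames $y$ and all $t\in[1,2]$. So if $T\ge1$ and $g,g'\in G$ lift $\hat\Phi(y)$ and $\hat\Phi(ya_T)$, then
\[
g^{-1}g'=a_{t_1}u_1\cdots a_{t_N}u_N\,l,
\]
where $t_i\in[1,2]$, $\sum t_i=T$, $l\in L$, and each $u_i$ is within $O(\Delta)$ of the identity.

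Write $\xi\in\mathfrak g$ as $\xi'+\xi''$, where $\xi'$ is in the top eigenspace of $\Ad(a_1)$ and $\xi''$ is in the sum of the other eigenspaces. Use an inner product for which the eigenspaces are orthogonal. For small $\Delta$, each $\Ad(a_{t_i}u_i)$ preserves the cone $|\xi''|\le|\xi'|$, and on this cone it multiplies $|\xi'|$ by at least a fixed factor greater than $1$. Hence the norm of $\Ad(g^{-1}g')$ grows exponentially in $T$.

Apply this to the geodesic from a base point of $\H^2$ to its image under $\g\in\pi_1(S)$. We find that $\log\|\Ad\,\phi(\g)\|$ grows at least linearly in the word length of $\g$. It is also bounded above by a constant times the word length of $\phi(\g)$ in $\Gamma$. Thus $\phi$ is a quasi-isometric embedding. Its kernel is finite, and hence trivial.
\end{proof}

\end{document}
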